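\documentclass[10pt]{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage[all]{xy}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{exa}[thm]{Example}
\newtheorem{rem}[thm]{Remark}

\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\per}{per}
\DeclareMathOperator{\divisor}{div}
\newcommand{\oo}{\mathcal{O}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
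\newcommand{\cD}{\mathcal{D}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\vf}{\varphi}
\newcommand{\ve}{\varepsilon}
\newcommand{\wt}{\widetilde}

\begin{document}

\title{Factorisation and deformation of volume preserving\\
birational maps of $3$-folds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Every log canonical Calabi--Yau $3$-fold pair has a crepant terminal model
that is log smooth along the boundary. We factor every volume preserving
birational map between two such models into a toroidal modification and
ordinary blow-ups, then flops away from the boundary, then the inverse
operations. Flips are never needed, although they are in dimension~$4$. For
rationally connected $3$-folds we prove that all volume preserving birational
maps deform as soon as the Picard group of the boundary does. In particular,
the members of a family that have a toric model form a union of
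Noether--Lefschetz loci.
\end{abstract}

\tableofcontents

\section{Introduction}

Usnich~\cite{Usnich} and Blanc~\cite{Blanc} found generators for the group of
birational maps of $\GG_m^2$ that preserve the invariant volume form. Corti
and Kaloghiros~\cite{CK} gave a substitute in all dimensions. They lift a
volume preserving birational map of Calabi--Yau pairs to a chain of flips,
flops and inverse flips, and from this they obtain a factorisation into volume
preserving Sarkisov links.

These factorisations are hard to use even for $3$-folds. They pass through
non-Gorenstein singularities, and an inverse flip can disappear when the
variety is deformed. We show that in dimension~$3$ both difficulties can be
avoided, and we use this to study how volume preserving birational geometry
varies in families. We work over $\CC$.

\begin{thm}\label{thm:fact}
Let $\vf\colon (X,D)\dashrightarrow (X',D')$ be a volume preserving birational
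map of neat Calabi--Yau $3$-fold pairs. There is a commutative diagram of
volume preserving maps of neat pairs
\[
\xymatrix{Y\ar[d]_g\ar@{-->}[r]^\chi & Y'\ar[d]^{g'}\\
X\ar@{-->}[r]^\vf & X'}
\]
in which:
\begin{enumerate}[(1)]
\item $Y$ is obtained from $X$, and $Y'$ from $X'$, by a toroidal modification
followed by elementary blow-ups of points and curves;
\item $\chi$ is a composition of flops of curves disjoint from the boundary.
In particular, $\chi$ is an isomorphism between neighbourhoods of the two
boundaries.
\end{enumerate}
\end{thm}

We now explain the terms in this statement, and then give the results on
deformations, Theorem~\ref{thm:def} and its corollaries.

\begin{dfn}
\begin{enumerate}[(1)]
\item A \emph{CY pair} is a projective log canonical pair $(X,D)$ with $D$
reduced and $K_X+D\sim0$. We fix a rational volume form $\omega$ with
$\divisor\omega=-D$. The discrepancy of a divisorial valuation $E$ is then the
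integer $a(E)=\ord_E\omega\geq-1$.
\item A birational map of CY pairs is \emph{volume preserving} if it matches
the two forms up to a constant.
\item A CY pair is \emph{neat} if $X$ is $\QQ$-factorial and terminal, $X$ is
nonsingular along $D$, and $D$ has simple normal crossings (snc). In this case
$K_X\sim-D$ is Cartier.
\item The \emph{strata} of a neat $3$-fold pair are the components of $D$, its
irreducible double curves, and its triple points.
\end{enumerate}
\end{dfn}

Neatness does not restrict the birational class:

\begin{pro}\label{pro:neat}
For every CY $3$-fold pair $(X,D)$ there is a volume preserving birational
morphism $(Y,D_Y)\to(X,D)$ from a neat pair.
\end{pro}

\begin{dfn}\label{dfn:elem}
Let $(X,D)$ be a neat $3$-fold pair. A \emph{toroidal modification} is the
birational morphism defined by a nonsingular projective subdivision of the
cone complex of $D$. An \emph{elementary blow-up} is the ordinary blow-up of
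one of the following centres:
\begin{enumerate}[(I)]
\item a double curve or a triple point of $D$;
\item a point lying on exactly two components of $D$;
\item an irreducible reduced curve in $D\setminus\Sing D$, complete and
possibly singular;
\item a nonsingular irreducible curve in a component $D_i$ that meets $D-D_i$
in a single point, transversally.
\end{enumerate}
For toroidal modifications and for type I, the new boundary is the reduced
preimage of $D$. In the other cases it is the strict transform.
\end{dfn}

\begin{rem}
A toroidal modification is a composition of blow-ups and blow-downs of
strata~\cite{AMR}. Thus elementary blow-ups, their inverses, and flops away
from the boundary generate all volume preserving maps between neat $3$-fold
pairs. This applies in particular to the volume preserving birational maps of
$\GG_m^3$.
\end{rem}

\begin{dfn}
Let $(S,0)$ be a germ of a complex manifold. A \emph{deformation} of a neat
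pair $(X,D)$ is a flat proper morphism $\cX\to S$ with central fibre $X$,
together with a relative snc divisor $\cD$ extending $D$. The singular points
of $X$ may be deformed in any way.

A volume preserving map $\vf\colon(X,D)\dashrightarrow(X',D')$ \emph{extends}
to the deformation if there are a flat proper $\cX'\to S$ with central fibre
$X'$ and a bimeromorphic map $\cX\dashrightarrow\cX'$ over $S$ that restricts
to $\vf$ over $0$, and to a volume preserving map of CY pairs
$(X_s,D_s)\dashrightarrow(X'_s,D'_s)$ over every $s\in S$.
\end{dfn}

\begin{thm}\label{thm:def}
Let $(\cX,\cD)\to S$ be a deformation of a rationally connected neat CY
$3$-fold pair $(X,D)$. Assume that the restriction $\Pic\cD\to\Pic D$ is
surjective. Then every volume preserving birational map
$(X,D)\dashrightarrow(X',D')$, where $X'$ has rational singularities, extends
to the deformation.
\end{thm}

The target can be any Mori fibred CY pair in the sense of~\cite{CK}. The
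hypothesis does not mention the map, and no base change is required.

\begin{rem}
The hypothesis cannot be dropped. Let $D\subset\PP^3$ be a nonsingular quartic
containing a line, and let $X'$ be the blow-up of the line. The form
$(L,L')\mapsto-K\cdot L\cdot L'$ has rank~$2$ on the Picard group of every
small deformation of $X'$. Hence $\PP^3\dashrightarrow X'$ does not extend to
a family whose very general boundary has Picard number~$1$.
\end{rem}

A \emph{toric model} of a CY $3$-fold pair is a volume preserving birational
map to $\PP^3$ with its four coordinate planes. A neat pair with a toric model
is rationally connected and \emph{maximal}, that is, $D$ has a triple point.
For a rationally connected maximal neat pair, let
$\Lambda\subset\bigoplus_i\Pic D_i$ be the lattice of collections of line
bundles whose degrees agree on every double curve. The obstruction to gluing
such a collection is the \emph{period homomorphism} in the exact sequence
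\begin{equation}\label{eq:per}
0\to\Pic D\to\Lambda\xrightarrow{\ \per\ }\CC^\times .
\end{equation}
Consider a flat projective family $(\cX,\cD)\to S$ of such pairs over a
nonsingular connected algebraic variety, with $\cD$ relatively snc. After a
finite \'etale base change $\Lambda$ is constant, and the periods define a
morphism $\per\colon S\to\Hom(\Lambda,\CC^\times)$; see
Section~\ref{sec:toric}.

\begin{cor}\label{cor:toric}
Suppose that $(X_s,D_s)$ has a toric model, and let $H$ be the smallest
algebraic subgroup of $\Hom(\Lambda,\CC^\times)$ containing $\per(s)$. Then
all fibres over every irreducible component of $\per^{-1}(H)$ through $s$ have
toric models.
\end{cor}

For instance, a single fibre with a toric model and multiplicatively
independent periods forces all fibres to have toric models. There is also an
arithmetic consequence.

\begin{cor}\label{cor:height}
Suppose that $S$ is a curve, that the family is defined over
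$\overline{\QQ}$, and that every period that is constant on $S$ is a root of
unity. Then either all fibres have toric models, or those that do lie over a
set of algebraic points of bounded height. In the second case only finitely
many lie over points of any given degree.
\end{cor}

The closest result to Theorem~\ref{thm:fact} is the general factorisation
theorem of~\cite{CK}. There, $g$ and $g'$ are produced by the minimal model
program and $\chi$ may contain flips and inverse flips. Chen and
Hacon~\cite{CH} factor $3$-fold flips into divisorial extractions, flops and
divisorial contractions. Strong factorisation for ordinary birational maps of
$3$-folds is proved in the recent preprint~\cite{Oda3}. Its blow-ups need not
be crepant, and we do not use it.

As for families, Chambert-Loir, Kontsevich and Tschinkel~\cite{CLKT} show that
volume preserving equivalence passes from the generic fibre to special fibres.
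Theorem~\ref{thm:def} goes in the opposite direction. The stronger property of
being of cluster type is studied in families of Fano varieties by Ji and
Moraga~\cite{JM}. Moraga and Oda~\cite[Theorem~1.1]{MO} prove that it is
constant in suitable equisingular families of terminal Fano $3$-folds. A
general toric model, unlike a cluster type structure, may extract divisors of
discrepancy~$0$, and deforming these is the main point of our proof. For
comparison, ordinary rationality is not a deformation invariant in
dimension~$4$~\cite{HPT}, and as far as we know the question is open in
dimension~$3$.

The results fall short of a full analogue of the theorem of Usnich and Blanc:
we generate a groupoid of $3$-folds, and we do not find generators for the
group of $\GG_m^3$. Theorem~\ref{thm:fact} fails in dimension~$4$
(Example~\ref{exa:4}), and we have no proof of an analogue of
Theorem~\ref{thm:def} there. We also do not decide whether the existence of a
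toric model really can jump along the loci of Corollary~\ref{cor:toric}.

Section~\ref{sec:mmp} contains the arguments that use the minimal model
program. Section~\ref{sec:blow} proves Theorem~\ref{thm:fact},
Section~\ref{sec:def} proves Theorem~\ref{thm:def}, and
Section~\ref{sec:toric} deduces the corollaries.

\section{Birational geometry of CY $3$-fold pairs}\label{sec:mmp}

Standard facts on singularities and the minimal model program (MMP) are used
as in~\cite{KM98}.

\begin{proof}[Proof of Proposition~\ref{pro:neat}]
Let $W\to X$ be a log resolution. Write $\divisor_W\omega=F-D_W$, where $F$
and $D_W$ are effective with no common components. By~\cite[\S~2]{CK}, the MMP
for $K_W+D_W$ over $X$ ends with a dlt CY pair $(Y,D_Y)$ such that $Y$ is
$\QQ$-factorial and terminal and $Y\to X$ is volume preserving. Moreover
$W\setminus\Supp F$ maps isomorphically onto an open subset $V\subset Y$. We
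show that this pair is neat. Only the closed points $y\in D_Y\setminus V$ need
attention.

Let $G$ be a component of $D_Y$ through $y$. It is normal. Let $G_W$ be its
transform on $W$, and $\eta$ the residue of $\omega$ along it. On $G_W$ the
divisor of $\eta$ is $(F-D_W+G_W)|_{G_W}$, which has snc support. It follows
that $\ord_e\eta\geq1$ for every divisorial valuation $e$ of $\CC(G)$ whose
centre on $G_W$ lies in $\Supp F$. This includes all valuations with centre
$y$ on $G$.

On $G$ we have $\divisor\eta=-\Delta$, where the different $\Delta$ is an
effective integral divisor whose support contains $G\cap(D_Y-G)$. We have just
seen that $(G,\Delta)$ is terminal at $y$. Therefore $G$ is nonsingular at $y$
and $y\notin\Delta$. In particular $D_Y=G$ near $y$.

Let $\wt Y\to Y$ be the index one cover at $y$. It has a single point over
$y$, and it is \'etale elsewhere because terminal $3$-fold singularities are
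isolated. The preimage $\wt G$ of $G$ is normal, since $(\wt Y,\wt G)$ is plt.
By purity $\wt G\to G$ is \'etale, so the cover has degree~$1$. Thus
$G\sim-K_Y$ is a nonsingular Cartier divisor at $y$, and $Y$ is nonsingular
there.
\end{proof}

\begin{lem}\label{lem:neat}
A toroidal modification or an elementary blow-up of a neat pair is a volume
preserving morphism from a neat pair.
\end{lem}

\begin{proof}
This is immediate except in type III. There the centre $C$ is given in local
analytic coordinates by $x=f(y,z)=0$, where $D=(x=0)$ and $f$ is reduced. The
blow-up has two charts. The chart $x=vf$ is nonsingular and contains the
strict transform $(v=0)$ of $D$, which maps isomorphically to $D$. The chart
$xu=f(y,z)$ has only isolated $cA$ points, and these are terminal.

The exceptional divisor $E$ is a $\PP^1$-bundle over $C$, so it is a prime
Cartier divisor, and $a(E)=0$. Every other prime divisor differs from a
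pullback by a multiple of $E$. Hence the blow-up is $\QQ$-factorial.
\end{proof}

\begin{dfn}
A rational map from a neat $3$-fold pair $(Y,D_Y)$ is \emph{almost regular on
the boundary} if it is regular at all points of $D_Y$ except possibly finitely
many nonsingular points of $D_Y$.
\end{dfn}

\begin{lem}\label{lem:flops}
Let $\psi\colon(Y,D_Y)\dashrightarrow(X',D')$ be a volume preserving map from
a neat $3$-fold pair to a CY pair. Assume that $\psi$ is almost regular on the
boundary. Then:
\begin{enumerate}[(1)]
\item $\psi^{-1}$ contracts no divisor;
\item there is a sequence $Y\dashrightarrow Y^+$ of flops of curves disjoint
from the boundary such that $Y^+\to X'$ is a morphism.
\end{enumerate}
\end{lem}

\begin{proof}
Let $E\subset X'$ be a prime divisor, so that $a(E)\leq0$, and suppose that
$E$ is exceptional over $Y$. Its centre lies in $D_Y$ because $Y$ is terminal.
The centre is not a nonsingular closed point of $D_Y$, for that would give
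$a(E)\geq1$. So $\psi$ is regular at the generic point of the centre. The
centre of $E$ on $X'$ then has dimension at most~$1$, a contradiction. This
proves (1).

Let $A$ be a general very ample divisor on $X'$ and $M$ its transform on $Y$.
The base locus of the transform of $|A|$ meets $D_Y$ in finitely many
nonsingular points. Thus $(Y,D_Y+\ve M)$ is dlt for small $\ve>0$. Run the MMP
for
\[
K_Y+D_Y+\ve M\sim_\QQ\ve M .
\]
Let $R$ be a ray contracted at the first step. The curves in $R$ lie in the
base locus. Hence the contraction is small and none of these curves lies in
$D_Y$, so $K_Y\cdot R=-D_Y\cdot R\leq0$. A Gorenstein terminal $3$-fold has no
small $K$-negative extremal contraction~\cite{Ben,Cut}. Therefore
$D_Y\cdot R=0$, and the step is a flop of curves disjoint from $D_Y$. The new
pair is neat and the hypothesis still holds, so the same applies to all later
steps. The program ends with a pair $Y^+$ on which the transform $M^+$ is nef.

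Take a common resolution $p\colon W\to Y^+$, $q\colon W\to X'$, and write
$p^\star M^+=q^\star A+N$ with $N$ effective and $p$-exceptional. By (1), $N$
is $q$-exceptional. It is also $q$-nef, so $N=0$ by the negativity lemma.
Hence $q$ contracts the fibres of $p$, which proves (2).
\end{proof}

\begin{exa}\label{exa:4}
In dimension~$4$ flops do not suffice. Let $V\subset\PP^4\times\PP^4$ be a
general intersection of five divisors of bidegree $(1,1)$. This is a
Calabi--Yau $3$-fold of Picard number~$2$, and each projection contracts
finitely many $(-1,-1)$-curves. Let $V_1$ and $V_2$ be the two flops, and let
$A$ be ample on $V_1$. Take
\[
X=\PP_{V_1}(\oo\oplus\oo(A)),\qquad X'=V_2\times\PP^1,
\]
each with two disjoint sections as boundary. These pairs are related by a
volume preserving birational map.

Suppose that $Y\to X$ and $Y'\to X'$ are volume preserving morphisms from
$\QQ$-factorial CY pairs, and that $Y\dashrightarrow Y'$ is a composition of
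flops. Let $G\subset X$ be the section with normal bundle $\oo(-A)$. Its
transforms on $Y$ and $Y'$ are normal, and the residue of $\omega$ has no
zeros on them, so they are isomorphic to $V_1$ and $V_2$. Let $L_1$ and $L_2$
be the restrictions of $K_Y$ and $K_{Y'}$ to these transforms. The class
$L_1-A$ is effective, so $L_1\not\equiv0$.

Since flops preserve the canonical class, $L_1$ and $L_2$ have the same
pullback to a common resolution. Let $L$ be their transform on $V$. Comparing
coefficients along the blow-up of a flopping curve $C\subset V$ of either kind
gives $L\cdot C=0$. These curves span $N_1(V)$, so $L\equiv0$, a
contradiction.
\end{exa}

\section{Blowing up along the boundary}\label{sec:blow}

We improve a birational map in three stages: at the generic points of the
strata, at the remaining points of the double curves, and at the generic
points of the remaining curves in the boundary. All local rings in this
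section are viewed inside one function field.

\subsection{The generic points of the strata}

The cone complex $\Sigma(X,D)$ of a neat pair has one cone for each stratum.
The cone consists of the valuations that are monomial in local equations of
the components of $D$ at the generic point of that stratum. We use three
standard facts.
\begin{enumerate}[(a)]
\item For a nonzero ideal sheaf $\mathfrak b$, the function
$v\mapsto v(\mathfrak b)$ is rational and piecewise linear on $\Sigma(X,D)$.
\item Every rational subdivision of $\Sigma(X,D)$ is refined by one obtained
from a sequence of blow-ups of strata~\cite{DCP,AMR}.
\item If two neat pairs are related by a volume preserving map, their cone
complexes have a common subdivision. Indeed both consist of the
quasi-monomial valuations of log discrepancy~$0$, and the polar divisor of
$\omega$ on a common log resolution gives such a subdivision;
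compare~\cite{dFKX}.
\end{enumerate}

\begin{lem}\label{lem:strata}
Let $(X,D)$ be a neat $3$-fold pair and $\vf\colon X\dashrightarrow X'$ a
birational map to a projective variety.
\begin{enumerate}[(1)]
\item After blow-ups of type I, $\vf$ is regular at the generic point of every
stratum.
\item Suppose that $(X',D')$ is neat and $\vf$ is volume preserving. After a
toroidal modification of each pair, $\vf$ matches the strata bijectively and
is an isomorphism at their generic points.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\zeta$ be the generic point of a stratum, and $x_1,\dots,x_c$ equations
of the components through it. Suppose that $\mathfrak a\subset\oo_\zeta$ is an
ideal such that $v(\mathfrak a)$ is linear on the cone of $\zeta$. Then
$\mathfrak a$ is principal. Indeed, write $\mathfrak a=x^m\mathfrak a_0$ with
$m_i=\ord_{x_i}\mathfrak a$. By linearity $v(\mathfrak a_0)=0$ for $v$ in the
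interior of the cone. Such a $v$ has centre $\zeta$, so $\mathfrak a_0=(1)$.

Let $\mathfrak b$ be the base ideal, near $D$, of a linear system defining
$\vf$. By (a) and (b), blow-ups of strata make $v(\mathfrak b)$ linear on all
cones. This proves (1).

For (2), let $\mathfrak b'$ be the corresponding ideal for $\vf^{-1}$. By
blowing up strata, choose a subdivision $\Sigma_1$ of $\Sigma(X,D)$ that
refines $\Sigma(X',D')$ and on whose cones $v(\mathfrak b)$ and
$v(\mathfrak b')$ are linear. In the same way choose a subdivision $\Sigma_2$
of $\Sigma(X',D')$ that refines $\Sigma_1$. Since $\Sigma_2$ is projective
over $\Sigma(X',D')$, it is projective over $\Sigma_1$, and hence over
$\Sigma(X,D)$. It defines toroidal modifications $X_2\to X$ and $X_2'\to X'$.

Fix a cone of $\Sigma_2$, and let $\zeta\in X_2$ and $\zeta'\in X'_2$ be the
corresponding generic points. As in (1), $X_2\dashrightarrow X'$ is regular at
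$\zeta$. The morphism $X_2'\to X'$ is the blow-up of a monomial ideal
$\mathfrak c$, and $v(\mathfrak c)$ is linear on our cone. So
$\mathfrak c\,\oo_\zeta$ is principal, and $X_2\dashrightarrow X'_2$ is
regular at $\zeta$. It sends $\zeta$ to $\zeta'$, because these points are the
centres of the same valuation. The argument is symmetric, so
$\oo_\zeta=\oo_{\zeta'}$.
\end{proof}

\subsection{Points of codimension one on a stratum}

Let $Z$ be a stratum of codimension $c\in\{1,2\}$ in $X$. Let $\xi\in Z$ be a
point of codimension one in $Z$ that lies on no smaller stratum. The ring
$A=\oo_{X,\xi}$ has regular parameters $x_1,\dots,x_c,z$, where the $x_i$ are
equations of the components containing $Z$. Consider the local ring
\[
B=\{f\in\oo_{X,Z}\mid f|_Z\in\oo_{Z,\xi}\}.
\]
For $\ba=(a_1,\dots,a_c)$ with all $a_i\geq1$, let $A_\ba$ be the localisation
of
\[
A[x_1/z^{a_1},\dots,x_c/z^{a_c}]\subset B
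\]
at the maximal ideal generated by $z$ and the $x_i/z^{a_i}$. An element of
$A_\ba$ is a unit if and only if it is a unit of $B$. These rings are iterated
dilatations, as in N\'eron's smoothening process~\cite[Chapter~3]{BLR}.

\begin{rem}\label{rem:realise}
The ring $A_\ba$ is reached by elementary blow-ups, as the local ring at the
point over $\xi$ on the strict transform of $Z$.

Let $c=2$, and say $a_1\geq a_2$. Make $a_2$ blow-ups of type II, always at the
point over $\xi$ on the double curve. Then make $a_1-a_2$ blow-ups of type IV
along the curve in which the last exceptional plane meets the first component.
Nothing changes near the other points of $\Sing D$.

Let $c=1$, and assume that the closure of $\xi$ misses $\Sing D$. Make $a_1$
blow-ups of type III along this curve. Nothing changes near $\Sing D$ or at
the generic points of the other curves in $D$.
\end{rem}

\begin{lem}\label{lem:dilate}
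\begin{enumerate}[(1)]
\item Every element of $B$ lies in $A_\ba$ when all $a_i$ are large.
\item Let a rational map from $X$ to a projective variety be regular at the
generic point of $Z$. Then it is regular on $\Spec A_\ba$ when all $a_i$ are
large.
\item Let $\xi'\in Z'\subset X'$ be a second set of data of the same kind.
Suppose that $\oo_{X,Z}=\oo_{X',Z'}$, compatibly with the boundary components,
and that $\oo_{Z,\xi}=\oo_{Z',\xi'}$. Then $A_\ba=A'_{\ba'}$ for some $\ba$
and $\ba'$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Write an element of $B$ as $g/h$, with $g,h\in A$ and $h|_Z\neq0$. Modulo
$(x_1,\dots,x_c)$ we have $h\equiv uz^k$ and $g\equiv wz^k$, where
$u\in A^\times$ and $w\in A$. If all $a_i>k$, then $g/z^k$ belongs to $A_\ba$
and $h/z^k$ is a unit of $A_\ba$.

(2) The restriction of the map to $Z$ is regular at $\xi$, by the valuative
criterion. Choose an affine open subset of the target containing the image of
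$\xi$ under this restriction. Its coordinate functions pull back to elements
of $B$, and we apply (1).

(3) The hypotheses give $B=B'$. We can write
\[
z'=\beta z,\qquad x_i'=\beta_iz^{d_i}x_i,
\qquad\text{with }\beta,\beta_i\in B^\times\text{ and }d_i\in\ZZ .
\]
Put $a_i'=a_i+d_i$. The ring $A'$ is a localisation of a finitely generated
subalgebra of $B$. When all $a_i$ are large, $A_\ba$ contains this subalgebra
and the elements $\beta^{-1}$ and $\beta_i$. It then contains
\[
x_i'/(z')^{a_i'}=\beta_i\,\beta^{-a_i'}\,x_i/z^{a_i}.
\]
The elements inverted in forming $A'_{\ba'}$ are units of $B$, so
$A'_{\ba'}\subset A_\ba$. The $d_i$ are fixed, so by symmetry the opposite
inclusion also holds when all $a_i$ are large.
\end{proof}

\begin{pro}\label{pro:oneside}
A birational map from a neat $3$-fold pair to a projective variety becomes
almost regular on the boundary after blow-ups of types I, II and III.
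\end{pro}

\begin{pro}\label{pro:twosides}
Let $\vf$ be a volume preserving map of neat $3$-fold pairs. After a toroidal
modification and blow-ups of types II, III and IV on each side, both $\vf$ and
$\vf^{-1}$ are almost regular on the boundary.
\end{pro}

\begin{proof}[Proof of Proposition~\ref{pro:oneside}]
After Lemma~\ref{lem:strata}(1), the map is undefined at only finitely many
points of $\Sing D$, none of them a triple point. We remove these by blow-ups
of type II, using Lemma~\ref{lem:dilate}(2) with $a_1=a_2$. The finitely many
curves of indeterminacy in $D$ are now disjoint from $\Sing D$. We remove them
by blow-ups of type III, using the same lemma with $c=1$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pro:twosides}]
First apply Lemma~\ref{lem:strata}(2). Then $\vf$ identifies corresponding
double curves, as these are nonsingular and projective. It is a local
isomorphism at all but finitely many of their points, including all triple
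points. Apply Lemma~\ref{lem:dilate}(3) and Remark~\ref{rem:realise} at each
remaining point. Now $\vf$ is an isomorphism between neighbourhoods of
$\Sing D$ and $\Sing D'$.

Consider the induced birational map $D_i\dashrightarrow D'_i$ of corresponding
components. It preserves the residue of the volume form up to a constant. A
curve contracted by this map would be sent to a point outside $\Sing D'$,
where the residue is regular. The residue would then vanish along the curve,
whereas it has no zeros on $D_i$. So no curve is contracted, and likewise for
the inverse. Thus $D_i$ and $D'_i$ have the same local rings in codimension
one.

There are finitely many curves in $D$ at whose generic point $\vf$ is not a
local isomorphism. They miss $\Sing D$, and the corresponding curves in $D'$
miss $\Sing D'$. Apply Lemma~\ref{lem:dilate}(3) and Remark~\ref{rem:realise}
with $c=1$ to each of them. After this, $\vf$ and $\vf^{-1}$ are local
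isomorphisms along the boundaries outside finitely many nonsingular points.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:fact}}

Let $\chi\colon Y\dashrightarrow Y'$ be the map given by
Proposition~\ref{pro:twosides}. Both pairs are neat by Lemma~\ref{lem:neat}.
Lemma~\ref{lem:flops}(1), applied to $\chi$ and $\chi^{-1}$, shows that $\chi$
is an isomorphism in codimension one. By Lemma~\ref{lem:flops}(2), flops away
from the boundary turn it into a small birational morphism $Y^+\to Y'$. This
is an isomorphism because $Y'$ is $\QQ$-factorial.\qed

\section{Deformations that keep the Picard group of the boundary}
\label{sec:def}

\subsection{Setup}

In this section $(X,D)$ is a rationally connected neat CY $3$-fold pair. Then
$H^i(X,\oo_X)=0$ for $i>0$. Line bundles on $X$ therefore extend uniquely to
any deformation, and its fibres are projective CY pairs. Adjunction, Serre
duality and the sequence
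\begin{equation}\label{eq:adj}
0\to\omega_X\to\oo_X\to\oo_D\to0
\end{equation}
give
\begin{equation}\label{eq:coh}
\omega_D\cong\oo_D,\qquad h^0(\oo_D)=h^2(\oo_D)=1,\qquad h^1(\oo_D)=0 .
\end{equation}

\begin{dfn}
A deformation $(\cX,\cD)\to S$ is \emph{full} if $\Pic\cD\to\Pic D$ is
surjective.
\end{dfn}

We lift a full deformation through the blow-ups of
Proposition~\ref{pro:oneside}, one at a time. Fullness is what allows a curve
of type III to deform. A point of type II always deforms, but it has to be
moved in the right way if the deformation is to stay full.

\begin{lem}\label{lem:descent}
Let $g\colon(\wt X,\wt D)\to(X,D)$ be a blow-up of type I or II. Then
$g_\star\oo_{\wt D}=\oo_D$ and $R^1g_\star\oo_{\wt D}=0$. Over any open subset
of $D$, a line bundle on $\wt D$ of degree zero on all $g$-contracted curves
is a pullback.
\end{lem}

\begin{proof}
We have $Rg_\star\omega_{\wt X}=\omega_X$ and $Rg_\star\oo_{\wt X}=\oo_X$.
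Pushing forward the sequence~\eqref{eq:adj} for $\wt X$ gives the first two
claims. By the exponential sequence, $R^1g_\star\oo^\times_{\wt D}$ injects
into $R^2g_\star\ZZ$. A nontrivial fibre of $\wt D\to D$ is $\PP^1$, $\PP^2$,
or two lines meeting in a point, and its second cohomology is detected by
degrees on curves. A line bundle of degree zero is thus trivial locally over
$D$, and so is the pullback of its direct image.
\end{proof}

\subsection{Moving a point on a double curve}

Let $p$ be a centre of type II on the double curve $\Gamma\subset D_1\cap D_2$.
Choose local parameters $x,y,z$ at $p$ with $D_1=(x=0)$ and $D_2=(y=0)$. Let
$(\wt X,\wt D)$ be the blow-up, $E$ the exceptional plane, and
$e_i=E\cap\wt D_i$. Define
\[
\delta\colon\Pic\wt D\to\ZZ,\qquad\delta(L)=L\cdot e_1-L\cdot e_2 .
\]
The next lemma is an infinitesimal version of the classical description of the
periods of a normal crossing surface~\cite{Carlson,FS}.

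\begin{lem}\label{lem:transverse}
Let $T=\Spec\CC[\ve]/(\ve^2)$. Let $\wt D_T$ be the strict transform of
$D\times T$ in the blow-up of $X\times T$ along the section $x=y=z-\ve=0$. A
line bundle $L$ on $\wt D$ with $\delta(L)\neq0$ does not extend to $\wt D_T$.
\end{lem}

\begin{proof}
Suppose that it does. Over $D\setminus p$ the deformation $\wt D_T$ is
trivial. Comparing the given extension with the trivial one gives a class
$\theta\in H^1(D\setminus p,\oo_D)$. We compute the restriction of $\theta$ to
$U\setminus p$, where $U=\Spec\oo_{D,p}$.

Put $m_i=L\cdot e_i$ and $m=m_1-m_2\neq0$. Over $U$, take on the $i$th
component of $\wt D_T$ the $m_i$th power of the ideal sheaf of its exceptional
divisor. Its restriction to the double curve is generated by
$(z-\ve)^{m_i}$. Glue the two sheaves by matching these generators. The result
is a line bundle whose central fibre has degrees $m_1,m_2$, and so is
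isomorphic to $L$ over $U$ by Lemma~\ref{lem:descent}. By the vanishing of
$R^1$ in that lemma, it is the only extension of $L$ over $U$.

Away from $p$, this line bundle is obtained by gluing two trivial bundles
along $\Gamma$ by means of the function
\[
(z-\ve)^m=z^m\bigl(1-m\ve/z\bigr).
\]
So on $U\setminus p$ we have $\theta=\pm m\,\partial(1/z)$, where $\partial$
is the connecting map on $U\setminus p$ of
\[
0\to\oo_D\to\oo_{D_1}\oplus\oo_{D_2}\to\oo_\Gamma\to0 .
\]
Functions on a punctured nonsingular surface extend over the puncture. The
kernel of $\partial$ therefore consists of the functions on $\Gamma$ that are
regular at $p$. It follows that the image of $\theta$ in
$H^1(U\setminus p,\oo_D)=H^2_p(\oo_D)$ is nonzero and is killed by $x$, $y$
and $z$.

By local duality, this image is a nonzero linear form on the fibre of
$\omega_D$ at $p$. The map $H^2_p(\oo_D)\to H^2(D,\oo_D)$ is dual to the
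restriction from $H^0(D,\omega_D)$ to the completed stalk at $p$. Since
$\omega_D$ has a nowhere vanishing section, $\theta$ has nonzero image in
$H^2(D,\oo_D)$. This contradicts the exactness of
\[
H^1(D\setminus p,\oo_D)\to H^2_p(\oo_D)\to H^2(D,\oo_D).\qedhere
\]
\end{proof}

\subsection{Lifting elementary blow-ups}

\begin{pro}\label{pro:lift}
Let $(\cX,\cD)\to S$ be a full deformation of $(X,D)$, and let
$g\colon(\wt X,\wt D)\to(X,D)$ be a blow-up of type I, II or III. Then the
centre extends to a subspace of $\cD$, flat over $S$, whose blow-up in $\cX$
is a full deformation of $(\wt X,\wt D)$. This blow-up is volume preserving on
every fibre.
\end{pro}

\begin{proof}
\emph{Type I.} The stratum extends because $\cD$ is relatively snc. By
Lemma~\ref{lem:descent}, $\Pic\wt D$ is generated by $g^\star\Pic D$ and the
restriction of $\oo(E)$, where $E$ is the exceptional divisor. All of these
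extend.

\emph{Type II.} We keep the notation of the previous subsection. Since
$E\cdot e_1=E\cdot e_2=-1$, Lemma~\ref{lem:descent} shows that $\ker\delta$ is
generated by $g^\star\Pic D$ and the restriction of $\oo(E)$. These line
bundles extend to the blow-up of any section of the relative double curve
through $p$. If $\delta=0$, any such section will do. Otherwise choose $L$ such
that $\delta(L)$ generates the image of $\delta$. It is enough to find a
section for which $L$ extends.

Let $P$ be the germ at $p$ of the relative double curve. It is smooth of
relative dimension one over $S$. Blow up the tautological section of
$\cX\times_SP\to P$, and let $\pi\colon\wt\cD\to P$ be the resulting family of
boundaries. By~\eqref{eq:coh} for $\wt D$, the sheaf $R^2\pi_\star\oo$ is free
of rank one and commutes with base change. The class $c_1(L)$ is a germ of a
section of $R^2\pi_\star\ZZ$, and its image in $R^2\pi_\star\oo\cong\oo_P$ is
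a function $f$ with $f(p)=0$.

By the exponential sequence and $H^1(\oo_{\wt D})=0$, the bundle $L$ extends
over a subgerm of $P$, reduced or not, exactly when $f$ vanishes on that
subgerm. Lemma~\ref{lem:transverse} now says that the derivative of $f$ along
the fibre of $P\to S$ is nonzero at $p$. So $(f=0)$ is a section of $P\to S$,
and it is the one we need.

\emph{Type III.} The centre $C$ is a Cartier divisor on $D$, and $\oo_D(C)$
extends to $\cD$ by fullness. As $C$ is integral, $H^0(\oo_D)\to H^0(\oo_C)$
is surjective. With~\eqref{eq:coh} this gives $H^1(\oo_D(-C))=0$, and then
$H^1(\oo_D(C))=0$ by Serre duality. Hence the section defining $C$ extends.
Its zero locus is a relative local complete intersection in $\cX$ that misses
$\Sing\cD$, so its blow-up commutes with base change. The strict transform of
$\cD$ is isomorphic to $\cD$, so the new deformation is full.

In all three cases the last assertion follows from the local descriptions of
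the blow-ups, as in Lemma~\ref{lem:neat}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:def}}

By Proposition~\ref{pro:oneside} and Lemma~\ref{lem:flops}, the given map
factors as
\[
X\xleftarrow{\ g\ }Y\overset{\chi}{\dashrightarrow}Y^+\xrightarrow{\ h\ }X'.
\]
Here $g$ is a composition of blow-ups of types I, II and III, $\chi$ is a
composition of flops away from the boundary, and $h$ is a birational morphism.

Repeated use of Proposition~\ref{pro:lift} extends $g$ to a morphism
$\cY\to\cX$ that is volume preserving on every fibre.

By~\cite[Theorem~11.10]{KM92}, a flopping contraction of a terminal $3$-fold
extends to any flat deformation over a germ, and the flop of the family exists
and commutes with base change. Thus $\chi$ extends to a map
$\cY\dashrightarrow\cY^+$ that is an isomorphism near the boundary and an
isomorphism in codimension one on every fibre.

Since $Y^+$ and $X'$ have rational singularities, $h_\star\oo=\oo$ and
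$R^1h_\star\oo=0$. By~\cite[Proposition~11.4]{KM92}, a morphism with these
properties extends to a morphism $\cY^+\to\cX'$ onto a flat deformation of its
target. For $s$ near $0$, the fibre $X'_s$ is normal and
$h_s\colon Y^+_s\to X'_s$ is birational. Let $D'_s$ be the direct image of the
boundary of $Y_s^+$. The volume form of $Y^+_s$ has divisor $-D'_s$ on $X'_s$.
So $(X'_s,D'_s)$ is a CY pair and $h_s$ is volume preserving.\qed

\section{Toric models in families}\label{sec:toric}

We first recall the construction of~\eqref{eq:per}, following~\cite{Carlson,FS}.
Let $(X,D)$ be rationally connected, maximal and neat. The surface $D$ is
connected by~\eqref{eq:coh}. A component containing a triple point has a nodal
anticanonical curve, so it is a rational surface and its double curves form a
cycle of rational curves. By connectedness this holds for all components. The
dual complex of $D$ is therefore a closed surface, and~\eqref{eq:coh} shows
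that it is a sphere $S^2$.

Given an element of $\Lambda$, choose gluing isomorphisms along the double
curves. Their failure to be compatible at the triple points is a class in
$H^2(S^2,\CC^\times)=\CC^\times$, and this is the period. In a projective
family the monodromy on $\bigoplus_i\Pic D_i$ is finite. The same construction
can then be carried out \'etale locally on the base, and it gives the morphism
$\per$. A collection of line bundles glues locally over the base exactly when
its period is identically~$1$.

The following lemma is a version of the specialisation theorem
of~\cite{CLKT}. We include the proof because our fibres may be singular.

\begin{lem}\label{lem:closed}
Let $(\cX,\cD)\to S$ be an algebraic family as in Corollary~\ref{cor:toric}.
If all fibres over a nonempty analytic open subset of $S$ have toric models,
then all fibres do.
\end{lem}

\begin{proof}
The points whose fibre has a toric model with graph of degree at most $d$ form
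a constructible set. By Baire's theorem, one of these sets is dense. Hence, for
any $s\in S$, there are a nonsingular pointed curve $(C,c)$ and a morphism
$(C,c)\to(S,s)$ such that the pulled back family $(\cX_C,\cD_C)$ has a toric
model over $\CC(C)$.

Let $t$ be a parameter at $c$, and let $\Omega$ generate the log canonical
sheaf of $(\cX_C,\cD_C+X_c)$ near $X_c$. The toric model gives birational
coordinates $x_1,x_2,x_3$ over $C$, with
\[
\Omega':=\frac{dx_1}{x_1}\wedge\frac{dx_2}{x_2}\wedge\frac{dx_3}{x_3}
\wedge\frac{dt}{t}=u\,\Omega,\qquad u\in\CC(C)^\times .
\]
The pair $(\cX_C,\cD_C+X_c)$ is log canonical near $X_c$, by inversion of
adjunction. Thus both forms have order at least $-1$ along every divisor over
$c$, and each has order exactly $-1$ along some divisor over $c$. It follows
that $u$ is a unit at $c$ and that $\ord_{X_c}\Omega'=-1$.

The valuation $\ord_{X_c}$ is therefore monomial in $x_1,x_2,x_3,t$. Its
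residue field is the function field of a torus, and the residue of $\Omega'$
is an invariant volume form on that torus. This is a toric model of
$(X_c,D_c)=(X_s,D_s)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:toric}]
By~\eqref{eq:per}, $H$ is the group of homomorphisms that are trivial on
$\Pic D_s$. Let $Z$ be a resolution of an irreducible component of
$\per^{-1}(H)$ through $s$, and let $0\in Z$ lie over $s$. The period of every
element of $\Pic D_s$ is identically~$1$ on $Z$. So the family over the germ
$(Z,0)$ is a full deformation, and by Theorem~\ref{thm:def} the toric model
$X_s\dashrightarrow\PP^3$ extends to it.

In the notation of the proof of that theorem, $X'_t\cong\PP^3$ for $t$ near
$0$, since $\PP^3$ is rigid. Each coordinate plane is the birational image of
a boundary component of $Y^+$. These components deform, and their images in
$X'_t$ are again four planes in general position. As $D'_t$ has degree~$4$, it
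is the sum of these planes. So all fibres near $0$ have toric models, and
Lemma~\ref{lem:closed} applied over $Z$ completes the proof.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:height}]
The classes with constant period form a primitive sublattice
$\Lambda_0\subset\Lambda$. Let $f_1,\dots,f_r$ be the periods of a basis of a
complement. These functions on $S$ are defined over $\overline{\QQ}$ and are
multiplicatively independent modulo constants.

Suppose that some fibre has no toric model, and that $(X_s,D_s)$ has one. By
Corollary~\ref{cor:toric}, some $\lambda\in\Lambda$ has period equal to $1$ at
$s$ but not identically. Then $\lambda\notin\Lambda_0$. Since the periods of
$\Lambda_0$ are roots of unity, the numbers $f_1(s),\dots,f_r(s)$ are
multiplicatively dependent. In particular $s$ is algebraic.

If $r=1$, then $f_1(s)$ is a root of unity, and the height of $s$ is bounded.
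If $r\geq2$, we use~\cite[Theorem~1]{BMZ}: on a curve in $\GG_m^r$ defined
over $\overline{\QQ}$ and contained in no translate of a proper subtorus, the
points that lie in proper algebraic subgroups have bounded height. The last
assertion of the corollary is Northcott's theorem.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AMR} D.~Abramovich, K.~Matsuki and S.~Rashid.
A note on the factorization theorem of toric birational maps after Morelli and
its toroidal extension. \emph{Tohoku Math. J.}, 51:489--537, 1999.

\bibitem{Ben} X.~Benveniste.
Sur le c\^one des $1$-cycles effectifs en dimension~$3$.
\emph{Math. Ann.}, 272:257--265, 1985.

\bibitem{Blanc} J.~Blanc.
Symplectic birational transformations of the plane.
\emph{Osaka J. Math.}, 50:573--590, 2013.

\bibitem{BMZ} E.~Bombieri, D.~Masser and U.~Zannier.
Intersecting a curve with algebraic subgroups of multiplicative groups.
\emph{Internat. Math. Res. Notices}, (20):1119--1140, 1999.

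\bibitem{BLR} S.~Bosch, W.~L\"utkebohmert and M.~Raynaud.
\emph{N\'eron models}. Springer, 1990.

\bibitem{Carlson} J.~A.~Carlson.
Extensions of mixed Hodge structures. In \emph{Journ\'ees de g\'eom\'etrie
alg\'ebrique d'Angers}, pages 107--127. Sijthoff and Noordhoff, 1980.

\bibitem{CLKT} A.~Chambert-Loir, M.~Kontsevich and Y.~Tschinkel.
Burnside rings and volume forms with logarithmic poles. arXiv:2301.02899.

\bibitem{CH} J.~A.~Chen and C.~D.~Hacon.
Factoring $3$-fold flips and divisorial contractions to curves.
\emph{J. Reine Angew. Math.}, 657:173--197, 2011.

\bibitem{CK} A.~Corti and A.-S.~Kaloghiros.
The Sarkisov program for Mori fibred Calabi--Yau pairs. arXiv:1504.00557.

\bibitem{Cut} S.~D.~Cutkosky.
Elementary contractions of Gorenstein threefolds.
\emph{Math. Ann.}, 280:521--525, 1988.

\bibitem{DCP} C.~De Concini and C.~Procesi.
Complete symmetric varieties II. In \emph{Algebraic groups and related
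topics}, Adv. Stud. Pure Math.~6, pages 481--513, 1985.

\bibitem{dFKX} T.~de Fernex, J.~Koll\'ar and C.~Xu.
The dual complex of singularities. In \emph{Higher dimensional algebraic
geometry}, Adv. Stud. Pure Math.~74, pages 103--129, 2017.

\bibitem{FS} R.~Friedman and F.~Scattone.
Type III degenerations of K3 surfaces. \emph{Invent. Math.}, 83:1--39, 1986.

\bibitem{HPT} B.~Hassett, A.~Pirutka and Y.~Tschinkel.
Stable rationality of quadric surface bundles over surfaces.
\emph{Acta Math.}, 220:341--365, 2018.

\bibitem{JM} L.~Ji and J.~Moraga. Toricity in families. Preprint, 2024.

\bibitem{KM92} J.~Koll\'ar and S.~Mori.
Classification of three-dimensional flips.
\emph{J. Amer. Math. Soc.}, 5:533--703, 1992.

\bibitem{KM98} J.~Koll\'ar and S.~Mori.
\emph{Birational geometry of algebraic varieties}.
Cambridge University Press, 1998.

\bibitem{MO} J.~Moraga and T.~Oda.
Cluster type boundaries on $\PP^3$. arXiv:2611.35850.

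\bibitem{Oda3} \emph{Oda's conjecture in dimension 3}. arXiv:2612.15257.

\bibitem{Usnich} A.~Usnich.
Symplectic automorphisms of $\mathbb{CP}^2$ and the Thompson group $T$.
arXiv:math/0611604.

\end{thebibliography}

\end{document}
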